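\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\numberwithin{equation}{section}
\def\rr{\mathbb{R}}
\def\rt{\mathbb{R}^3}
\def\rtp{\mathbb{R}^3_+}
\def\P{{\mathcal P}}
\def\Porth{{\mathcal P}^{\bot}}
\def\eps{\epsilon}
\def\dv{\operatorname{div}}
\def\test{C_c^\infty(\Omega)}
\newcommand{\step}[1]{\medskip\noindent{\bf Step #1:}}

\begin{document}

\title[Best Sobolev constants and Green's functions]{Best Sobolev constants, Green's functions and boundary singularities in dimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be any domain of $\rt$ and let $V$ be locally bounded in $\Omega$, with $-\Delta-V\geq 0$. We prove that $-\Delta-V$ satisfies the Sobolev inequality with the Euclidean best constant if and only if its Green's function lies everywhere below the Newtonian kernel, and that this happens if and only if its mass is nowhere positive. In that case every Hardy and Hardy--Sobolev inequality of $\rt$ holds for $-\Delta-V$ with its Euclidean constant. The proof uses no blow-up analysis, so $V$ may be arbitrarily singular on $\partial\Omega$.

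We apply this to two boundary singularities. For $V=\gamma|x|^{-2}$ on the half-space, extremals exist exactly when $\gamma$ exceeds an explicit number $\gamma^\star\approx0.65$, which settles a case left open by Ghoussoub and Robert. For $V=\frac14\operatorname{dist}(x,\partial\Omega)^{-2}$, the pointwise bound on the Green's function holds on every convex domain. We also extend the sharp Brezis--Nirenberg inequality, with the term $\frac14\lambda_1(\Omega)$, from the ball to all domains.
\end{abstract}
\maketitle

\section{Introduction}

Let $\Omega$ be a domain of $\rt$, possibly unbounded and nonsmooth, and let $V\in L^\infty_{loc}(\Omega)$. We assume throughout that
\begin{equation}\label{def:Q}
Q_V(u):=\int_\Omega\left(|\nabla u|^2-Vu^2\right)dx\geq 0\quad\hbox{for all }u\in\test .
\end{equation}
Let $\P$ be a linear subspace of $\rt$ with $\dim\P\geq2$, let $\pi$ be the orthogonal projection onto $\P$, and let $s\in[0,2)$. Define
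\begin{equation}\label{def:mu}
\mu_{s,\P}(\Omega,V)=\inf\left\{Q_V(u);\ u\in\test\hbox{ and }\int_\Omega\frac{|u|^{6-2s}}{|\pi(x)|^s}\,dx=1\right\}.
\end{equation}
We omit $V$ from the notation when $V\equiv0$. The constant $\mu_{s,\P}(\rt)$ is positive by Maz'ya \cite{Maz} and Badiale--Tarantello \cite{BaTa}. For $s=0$ it is the Sobolev constant $S=3(\pi/2)^{4/3}$.

When $V\equiv0$ and $s>0$, Ghoussoub and Robert \cite{GR09} studied the value and the attainability of \eqref{def:mu} in all dimensions. They showed that $\mu_{s,\P}(\Omega)=\mu_{s,\P}(\rt)$, with no extremal, if $\Porth$ meets $\Omega$. They also showed that negative curvature produces extremals if $\Porth$ only touches $\partial\Omega$. At the endpoint $s=2$ the singular weight becomes part of the operator. One is then led to potentials $V$ that blow up like the inverse square of the distance to a subset of $\partial\Omega$, and these are our main concern. In dimension $n\geq4$, a continuous potential that is positive at one point already lowers the Sobolev constant \cite{BN}. In dimension three the question is global.

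\medskip\noindent The global quantity involved is the mass. Let $\Gamma(x,y)=(4\pi|x-y|)^{-1}$. On a smooth bounded domain $\omega\Subset\Omega$ the form $Q_V$ is coercive, by \eqref{def:Q} and the strong maximum principle. So $-\Delta-V$ has a positive Dirichlet Green's function $G_\omega$ there. The function $R_\omega(\cdot,y)=G_\omega(\cdot,y)-\Gamma(\cdot,y)$ belongs to $W^{2,r}(\omega)$ for all $r<3$, and in particular it is continuous. We set
$$G_V(x,y)=\sup_{\omega}G_\omega(x,y),\qquad m_V(y)=\sup_\omega R_\omega(y,y).$$
Both quantities are increasing limits along any exhaustion of $\Omega$. If $G_V$ is finite, it is the minimal Green's function, and Harnack's inequality gives
$$G_V(x,y)=\frac1{4\pi|x-y|}+m_V(y)+o(1)\quad\hbox{as }x\to y.$$

For a smooth bounded $\Omega$ and a smooth bounded $V$, Brezis \cite{Bre} conjectured that the Sobolev constant of $Q_V$ equals $S$ if and only if $m_V\leq0$. This was proved by Druet \cite{Dru}; see also Esposito \cite{Esp} and Frank--K\"onig--Kova\v r\'\i k \cite{FKK}. These proofs analyze concentrating sequences. Our main result removes all assumptions on $\Omega$ and on the behavior of $V$ near $\partial\Omega$. It also shows that the condition on the diagonal controls the whole Green's function.

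\begin{thm}\label{th:main}
Let $\Omega$ be a domain of $\rt$ and let $V\in L^\infty_{loc}(\Omega)$ satisfy \eqref{def:Q}. The following assertions are equivalent.
\begin{trivlist}
\item {\rm (A)}\, $Q_V(u)\geq S\left(\int_\Omega u^6\,dx\right)^{1/3}$ for all $u\in\test$.
\item {\rm (B)}\, $m_V(y)\leq0$ for all $y\in\Omega$.
\item {\rm (C)}\, $G_V(x,y)\leq\dfrac1{4\pi|x-y|}$ for all $x\neq y$ in $\Omega$.
\item {\rm (D)}\, For every $u\in\test$ there is $v\in D^{1,2}(\rt)$ such that $v\geq|u|$ and $\int_{\rt}|\nabla v|^2\,dx\leq Q_V(u)$.
\item {\rm (E)}\, For all $y\in\Omega$ and all $\phi\in\test$,
\begin{equation}\label{ineq:E}
\int_\Omega\frac{|\nabla\phi|^2-V\phi^2}{|x-y|^2}\,dx\geq0 .
\end{equation}
\end{trivlist}
\end{thm}

By (D), the sharp Sobolev inequality for $Q_V$ implies every other inequality of $\rt$ that bounds a monotone functional of $|u|$ by the Dirichlet integral, with no loss in the constant. In the next statement, we say that \eqref{def:mu} is achieved if some minimizing sequence converges in $L^{6-2s}(\Omega,|\pi(x)|^{-s}dx)$. This covers extremals in $H^1_0(\Omega)$, when $Q_V$ is continuous on that space, and extremals in the completion of $\test$ for $Q_V$.

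\begin{coro}\label{coro}
Assume that the equivalent assertions of Theorem \ref{th:main} hold.
\begin{trivlist}
\item {\rm (A)}\, If $W\geq0$ and $\int_{\rt}Wv^2dx\leq\int_{\rt}|\nabla v|^2dx$ for all $v\in D^{1,2}(\rt)$, then $Q_V(u)\geq\int_\Omega Wu^2dx$ for all $u\in\test$.
\item {\rm (B)}\, $\mu_{s,\P}(\Omega,V)\geq\mu_{s,\P}(\rt)$ for all $s$ and $\P$. Equality holds if $s=0$ or if $\Porth\cap\Omega\neq\emptyset$. In these two cases the infimum is not achieved, provided that $\rt\setminus\Omega$ has positive measure.
\end{trivlist}
\end{coro}

\medskip\noindent We now turn to singular potentials, starting with a single point $0\in\partial\Omega$. Write $\mu_\gamma(\Omega)$ for the infimum \eqref{def:mu} with $s=0$ and $V=\gamma|x|^{-2}$, and write $m_\gamma$ for the mass. The corresponding problem in $\rr^n$, for $s\in[0,2)$, was studied by Bartsch--Peng--Zhang \cite{BPZ}, Chern--Lin \cite{CL} and Ghoussoub--Robert \cite{GR16,GR17}. On the half-space, with $\gamma<n^2/4$, these works decide whether extremals exist in all cases but one. The remaining case, pointed out in \cite{GR16,GR17}, is $n=3$, $s=0$, $\gamma>0$. On bounded domains, the existence theorem of \cite{GR17} in this case assumes that the mass is positive somewhere.

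Let $\gamma^\star$ be the unique root in $(0,\frac94)$ of
\begin{equation}\label{def:gstar}
\sum_{j=0}^\infty\left[\left(1-\frac{4\gamma}{(4j+3)^2}\right)^{-1/2}-1\right]=\frac14 .
\end{equation}
The left side increases from $0$ to $+\infty$ on this interval. Numerically, $\gamma^\star\approx0.65$.

\begin{thm}\label{th:point}
Let $0<\gamma<\frac94$.
\begin{trivlist}
\item {\rm (A)}\, If $\gamma\leq\gamma^\star$, then $\mu_\gamma(\rtp)=S$ and there is no extremal. If $\gamma>\gamma^\star$, then $\mu_\gamma(\rtp)<S$ and there is an extremal.
\item {\rm (B)}\, Let $\Omega$ be smooth and bounded, with $0\in\partial\Omega$, and assume that $-\Delta-\gamma|x|^{-2}$ is coercive on $\Omega$. If $\gamma\leq\gamma^\star$, then $\mu_\gamma(\Omega)$ is achieved if and only if $m_\gamma$ is positive at some point of $\Omega$. If $\gamma>\gamma^\star$, then $m_\gamma$ is always positive at some point of $\Omega$.
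\end{trivlist}
\end{thm}

\medskip\noindent At the other extreme, the singular set is the whole boundary. Let $\Omega\neq\rt$ be convex, let $d(x)=\operatorname{dist}(x,\partial\Omega)$ and $V=1/(4d^2)$. Then \eqref{def:Q} is the Hardy inequality with its best constant \cite{MMP}. A Sobolev remainder was obtained by Maz'ya \cite{Maz} on the half-space and by Filippas--Maz'ya--Tertikas \cite{FMT} on smooth bounded convex domains. Frank and Loss \cite{FL} obtained it with a constant independent of $\Omega$. On the half-space, Benguria, Frank and Loss \cite{BFL} computed the Green's function, observed that it lies below $\Gamma$, and deduced that the best constant is $S$. We show that the pointwise bound persists on every convex domain, where no formula is available.

\begin{thm}\label{th:convex}
Let $\Omega\neq\rt$ be a convex domain of $\rt$. Then the Green's function of $-\Delta-\frac1{4d^2}$ satisfies
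$$G(x,y)\leq\frac1{4\pi|x-y|}\quad\hbox{for all }x\neq y\hbox{ in }\Omega .$$
Consequently, for all $s\in[0,2)$, all $\P$ as above and all $u\in\test$,
\begin{equation}\label{ineq:convex}
\int_\Omega|\nabla u|^2dx\geq\frac14\int_\Omega\frac{u^2}{d^2}\,dx+\mu_{s,\P}(\rt)\left(\int_\Omega\frac{|u|^{6-2s}}{|\pi(x)|^s}\,dx\right)^{\frac1{3-s}} .
\end{equation}
\end{thm}

Thus, on convex domains of $\rt$, part (A) of \cite[Theorem 1.1]{GR09} remains true after the full Hardy term is subtracted. The case $s=0$ of \eqref{ineq:convex} is the three-dimensional case of a conjecture of Tertikas and Tintarev \cite{TT}, recalled in \cite{BFL,FL}. By Corollary \ref{coro}(A), the last term of \eqref{ineq:convex} may also be replaced by $\frac14\int_\Omega|x-y|^{-2}u^2dx$, for any $y\in\rt$.

Criterion (E) also gives new information for constant potentials. Let $\lambda_1(\Omega)\geq0$ be the bottom of the spectrum of the Dirichlet Laplacian.

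\begin{prop}\label{prop:BN}
For every domain $\Omega$ of $\rt$ and every $u\in\test$,
$$\int_\Omega|\nabla u|^2dx\geq\frac{\lambda_1(\Omega)}4\int_\Omega u^2dx+S\left(\int_\Omega u^6dx\right)^{1/3}.$$
\end{prop}

Brezis and Nirenberg \cite{BN} proved this for the ball, where the factor $\frac14$ is optimal. By symmetrization, their result gives the inequality on a general domain with $\lambda_1(\Omega)$ replaced by the smaller eigenvalue of the ball of the same volume.

\medskip\noindent The idea behind Theorem \ref{th:main} is that \eqref{ineq:E} is linear in its weight, and that a product of two Newtonian potentials is a positive superposition of the weights $|x-y|^{-2}$. Passing from a bound on the Green's function to a Sobolev inequality by duality is the method of \cite{BFL}. Theorem \ref{th:convex} is proved by the classical vector field method for Hardy inequalities (see for instance \cite{BFT}). The work there lies in finding the field, since \eqref{ineq:E} has no room to spare on the half-space.

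Section 2 contains the proofs of Theorem \ref{th:main} and Corollary \ref{coro}, and Section 3 that of Theorem \ref{th:point}. Theorem \ref{th:convex} occupies Sections 4 and 5. Proposition \ref{prop:BN} is proved in Section 6. We use the convention $\Delta=\sum_i\partial_{ii}$.

\section{Averaging over the pole and proof of Theorem \ref{th:main}}

If $U$ is smooth and positive on the support of $\phi\in\test$, an integration by parts gives
\begin{equation}\label{eq:gs}
Q_V(U\phi)=\int_\Omega U^2\left(|\nabla\phi|^2-V\phi^2\right)dx+\int_\Omega U(-\Delta U)\phi^2\,dx .
\end{equation}
We shall prove (A)$\Rightarrow$(E)$\Rightarrow$(D)$\Rightarrow$(A) and (B)$\Rightarrow$(E)$\Rightarrow$(C)$\Rightarrow$(B). The implication (D)$\Rightarrow$(A) is the Sobolev inequality applied to $v$. The implication (C)$\Rightarrow$(B) follows by letting $x\to y$ in $G_\omega\leq\Gamma$.

\step{2.1} We claim that (A) implies (E).

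Let $U=(\eps^2+|x-y|^2)^{-1/2}$. Then $-\Delta U=WU$, where $W=3\eps^2U^4$ satisfies $\|W\|_{3/2}=S$. By (A) and H\"older's inequality, $Q_V(U\phi)\geq\int WU^2\phi^2dx$. With \eqref{eq:gs}, this reads $\int U^2(|\nabla\phi|^2-V\phi^2)\,dx\geq0$. Letting $\eps\to0$ gives \eqref{ineq:E}.\hfill$\Box$

\step{2.2} We claim that (B) implies (E).

Choose $\omega$ containing $y$ and the support of $\phi$. Write $G,\Gamma,R$ for $G_\omega(\cdot,y)$, $\Gamma(\cdot,y)$, $R_\omega(\cdot,y)$, and let $X=\nabla\log(\Gamma/G)$. In $\omega\setminus\{y\}$ we have
$$\dv(\Gamma^2X)=\Gamma^2\left(|X|^2+V\right),\qquad \Gamma^2X=\frac\Gamma G\left(R\nabla\Gamma-\Gamma\nabla R\right).$$
Since $\nabla R\in L^3$, there are radii $r\to0$ along which $\int_{\partial B_r(y)}|\nabla R|=o(r)$. Along these radii, the flux of $\phi^2\Gamma^2X$ out of $B_r(y)$ tends to $-R(y)\phi(y)^2$. Expanding the square and integrating by parts, we find
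$$0\leq\int_{\omega\setminus B_r(y)}\Gamma^2|\nabla\phi+\phi X|^2dx=\int_\omega\Gamma^2\left(|\nabla\phi|^2-V\phi^2\right)dx+R(y)\phi(y)^2+o(1).$$
As $R(y)\leq m_V(y)\leq0$, we obtain \eqref{ineq:E}.\hfill$\Box$

\step{2.3} Assume (E). Let $f_1,f_2\in C_c^\infty(\rt)$ be nonnegative and nonzero, and let $U_i=\int\Gamma(\cdot,y)f_i(y)\,dy$. We claim that
\begin{equation}\label{ineq:product}
\int_\Omega U_1U_2\left(|\nabla\phi|^2-V\phi^2\right)dx\geq0
\end{equation}
for every Lipschitz function $\phi$ with compact support in $\Omega$.

By density we may take $\phi\in\test$. Inequality \eqref{ineq:E} also holds for $y\notin\Omega$, by \eqref{def:Q} and by \eqref{eq:gs} with the harmonic function $U=|x-y|^{-1}$. By Fubini's theorem, it is therefore enough to write $U_1U_2=\int|\cdot-y|^{-2}d\lambda(y)$ for some positive measure $\lambda$ on $\rt$.

For $y_1\neq y_2$, Feynman's formula $\frac{1}{\sqrt{AB}}=\frac1\pi\int_0^1\frac{d\tau}{\sqrt{\tau(1-\tau)}\,(\tau A+(1-\tau)B)}$ gives
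$$\frac1{|x-y_1||x-y_2|}=\frac1\pi\int_0^1\frac{1}{|x-z_\tau|^2+a_\tau^2}\,\frac{d\tau}{\sqrt{\tau(1-\tau)}},$$
where $z_\tau=\tau y_1+(1-\tau)y_2$ and $a_\tau=\sqrt{\tau(1-\tau)}\,|y_1-y_2|$. Next, let $P_a(x)=\pi^{-2}a\,(a^2+|x|^2)^{-2}$ be the Poisson kernel of $\rt$. For $a\geq0$ we have $(|x|^2+a^2)^{-1}=2\pi^2\int_a^\infty P_b(x)\,db$. The semigroup property $P_a*P_b=P_{a+b}$ then yields
$$\frac1{|x|^2+a^2}=\int_{\rt}\frac{P_a(y)}{|x-y|^2}\,dy\qquad(a>0).$$
Combining these two formulas and integrating against $f_1(y_1)f_2(y_2)$ gives the required representation.\hfill$\Box$

\step{2.4} We claim that (E) implies (D).

Let $u\in\test$. Let $f\in C_c^\infty(\rt)$ be nonnegative and nonzero, with Newtonian potential $U$. By \eqref{eq:gs} and \eqref{ineq:product} with $\phi=u/U$, we have $Q_V(u)\geq\int fu^2/U\,dx$. The Cauchy--Schwarz inequality gives
\begin{equation}\label{ineq:dual}
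\left(\int f|u|\,dx\right)^2\leq Q_V(u)\int fU\,dx .
\end{equation}

Let $v$ minimize the Dirichlet integral on the closed convex set $\{v\in D^{1,2}(\rt);\ v\geq|u|\}$. Then $-\Delta v\geq0$. Varying $v$ in the directions $\pm(v-|u|)$ shows that $\int|\nabla v|^2=\int\nabla v\cdot\nabla|u|$.

Let $v_\eps$ be a mollification of $v$. Let $\chi\in C_c^\infty(\rt)$ satisfy $0\leq\chi\leq1$ and $\chi=1$ on the support of $u$, and take $f=-\chi\Delta v_\eps$. Then
$$\int f|u|\,dx=\int\nabla v_\eps\cdot\nabla|u|\,dx\longrightarrow\int|\nabla v|^2dx\quad\hbox{as }\eps\to0 .$$
Moreover $\int|\nabla U|^2=\int fU\leq\int\nabla v_\eps\cdot\nabla U$, so that $\int fU\leq\int|\nabla v|^2$. Passing to the limit in \eqref{ineq:dual} gives $\int|\nabla v|^2\leq Q_V(u)$.\hfill$\Box$

\step{2.5} We claim that (E) implies (C).

Fix a smooth bounded domain $\omega\Subset\Omega$ and nonnegative, nonzero functions $f_1,f_2\in C_c^\infty(\omega)$. Let $U_i$ be as in Step 2.3, and set
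$$u_i=\int_\omega G_\omega(\cdot,y)f_i(y)\,dy,\qquad \phi_i=\frac{u_i}{U_i},\qquad\psi_i=\log\phi_i .$$
The functions $u_i$ belong to $W^{2,r}(\omega)$ for all finite $r$. By Hopf's lemma they are comparable to the distance to $\partial\omega$. So $\phi=\sqrt{\phi_1\phi_2}$, extended by zero, is Lipschitz. Applying \eqref{ineq:product} to it, and using $\frac14|\nabla\psi_1+\nabla\psi_2|^2\leq\frac12(|\nabla\psi_1|^2+|\nabla\psi_2|^2)$, we get
\begin{equation}\label{ineq:sum}
\sum_{i=1}^2\int_\omega u_1u_2\left(|\nabla\psi_i|^2-V\right)dx\geq0 .
\end{equation}

Let $J=u_2\nabla u_1-u_1\nabla u_2$. The equations satisfied by $u_i$ and $U_i$ give $\dv J=u_1f_2-u_2f_1$ and
$$\Delta\psi_1=-V-\frac{f_1}{u_1}+\frac{f_1}{U_1}+|\nabla\psi_1|^2-2\frac{\nabla u_1}{u_1}\cdot\nabla\psi_1 .$$
Therefore
$$\dv\left(u_1u_2\nabla\psi_1+\psi_1J\right)=u_1u_2\left(|\nabla\psi_1|^2-V\right)+f_1u_2(\phi_1-1-\psi_1)+f_2u_1\psi_1 .$$
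The field on the left tends to zero on $\partial\omega$, and the right side is bounded. We integrate over $\omega$ and use $1-\phi_1^{-1}\leq\psi_1\leq\phi_1-1$. This gives
$$\int_\omega u_1u_2\left(|\nabla\psi_1|^2-V\right)dx\leq\int_\omega f_2\,(U_1-u_1)\,dx=\iint(\Gamma-G_\omega)(x,y)f_2(x)f_1(y)\,dx\,dy .$$
The same holds with the indices exchanged, and the last integral is symmetric in $f_1,f_2$. By \eqref{ineq:sum} it is nonnegative. Since $f_1,f_2$ and $\omega$ are arbitrary, (C) follows. Theorem \ref{th:main} is proved.\hfill$\Box$

\medskip\noindent{\bf Proof of Corollary \ref{coro}.} Part (A) and the inequality in part (B) follow by applying the inequality of $\rt$ to the majorant $v$ given by (D). For the reverse inequality, concentrate a test function of $\rt$ at a point of $\Porth\cap\Omega$, or at any point of $\Omega$ if $s=0$. The term containing $V$ tends to zero because $V$ is locally bounded.

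Suppose now that a minimizing sequence $(u_k)$ converges to $u$ in $L^{6-2s}(|\pi(x)|^{-s}dx)$. A subsequence of the majorants $v_k$ converges weakly in $D^{1,2}(\rt)$ to some $v\geq|u|$ with $\int|\nabla v|^2\leq\mu_{s,\P}(\rt)$. The Hardy--Sobolev inequality forces $v=|u|$, and $v$ is an extremal for $\mu_{s,\P}(\rt)$. By its Euler--Lagrange equation, $v$ is superharmonic, hence positive almost everywhere in $\rt$. This is impossible, since $u$ vanishes outside $\Omega$.\hfill$\Box$

\section{A singular point on the boundary and proof of Theorem \ref{th:point}}

Let $V=\gamma|x|^{-2}$ with $0\leq\gamma<\frac94$. On $\rtp$, the form $Q_V$ is equivalent to the Dirichlet integral, because the Hardy constant of the half-space is $\frac94$.

\step{3.1} We claim that the mass of $\rtp$ is positive somewhere if and only if $\gamma>\gamma^\star$.

The substitution $u(x)=|x|^{-1/2}w(\log|x|,x/|x|)$ transforms $Q_V$ into $\int(|\nabla w|^2+(\frac14-\gamma)w^2)$ on $\rr\times\mathbb S^2_+$. Let $K_t(\theta)$ be the heat kernel of $\mathbb S^2$ at distance $\theta$. It is a decreasing function of $\theta\in[0,\pi]$; see \cite{Cha}. The Dirichlet heat kernel of $\mathbb S^2_+$ is obtained from $K_t$ by odd reflection.

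Both $G_V$ and $\Gamma$ are time integrals of heat kernels on the cylinder. Subtract one from the other and let $x\to y$. If $\vartheta\in(0,\frac\pi2]$ is the distance from $y/|y|$ to the equator, we get
$$|y|\,m_\gamma(y)=\int_0^\infty\frac{e^{-t/4}}{\sqrt{4\pi t}}\Big[e^{\gamma t}\big(K_t(0)-K_t(2\vartheta)\big)-K_t(0)\Big]dt .$$
The passage to the limit is justified by dominated convergence. Indeed the integrand is $O(t^{-1/2})$ near $t=0$, and it decays exponentially because $\gamma<\frac94$.

The right side is largest for $\vartheta=\frac\pi2$, that is at the unit vector $e$ of the axis. There,
$$K_t(0)-K_t(\pi)=\frac1{2\pi}\sum_{l\ \rm odd}(2l+1)e^{-l(l+1)t}.$$
The method of images gives $m_0(e)=-\frac1{8\pi}$. Subtracting the formula for $\gamma=0$ and integrating term by term, we obtain
$$m_\gamma(e)=-\frac1{8\pi}+\frac1{4\pi}\sum_{l\ \rm odd}(2l+1)\left[\frac1{\sqrt{(l+\frac12)^2-\gamma}}-\frac1{l+\frac12}\right].$$
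With $l=2j+1$, we see that $2\pi m_\gamma(e)$ is the left side of \eqref{def:gstar} minus $\frac14$. This proves the claim.\hfill$\Box$

\step{3.2} We prove part (A).

If $\gamma\leq\gamma^\star$, then Step 3.1 and Corollary \ref{coro} show that $\mu_\gamma(\rtp)=S$ and that there is no extremal. If $\gamma>\gamma^\star$, then $\mu:=\mu_\gamma(\rtp)<S$ by Theorem \ref{th:main}. The existence of an extremal is then standard (see \cite{BPZ,GR16}), and we recall the argument.

By Ekeland's principle, there is a minimizing sequence with $\|u_k\|_6=1$ and $-\Delta u_k-Vu_k-\mu u_k^5\to0$ in the dual of $D^{1,2}_0(\rtp)$. Let $A_j=\{2^j<|x|<2^{j+1}\}$. Summing the Sobolev inequalities on these shells and using Hardy's inequality gives $1\leq C\sup_j(\int_{A_j}u_k^6)^{2/3}$. After a dilation, we may assume that $\int_{A_0}u_k^6$ is bounded away from zero, and that $u_k\rightharpoonup u$.

Suppose that $u=0$. We test the equation with $\chi^2u_k$, where $\chi\in C_c^\infty(\rt\setminus\{0\})$ equals $1$ on $A_0$. This gives
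$$S\|\chi u_k\|_6^2\leq\int|\nabla(\chi u_k)|^2dx\leq\mu\|\chi u_k\|_6^2+o(1),$$
which contradicts $\mu<S$. Hence $u\neq0$, and $u$ solves the limit equation. So $\mu\|u\|_6^2\leq Q_V(u)=\mu\|u\|_6^6$. Since $\|u\|_6\leq1$, the function $u$ is an extremal.\hfill$\Box$

\step{3.3} We prove part (B).

We use the following result of Ghoussoub and Robert \cite{GR17}: if $\Omega$ is smooth and bounded, $0\in\partial\Omega$ and $\gamma<\frac94$, then $\mu_\gamma(\Omega)\leq\mu_\gamma(\rtp)$, and $\mu_\gamma(\Omega)$ is achieved whenever this inequality is strict.

Let $\gamma\leq\gamma^\star$, so that $\mu_\gamma(\rtp)=S$. If $m_\gamma$ is positive somewhere in $\Omega$, then $\mu_\gamma(\Omega)<S$ by Theorem \ref{th:main}, and the infimum is achieved. If $m_\gamma\leq0$, it is not achieved, by Corollary \ref{coro}. Finally, if $\gamma>\gamma^\star$, then $\mu_\gamma(\Omega)\leq\mu_\gamma(\rtp)<S$, and Theorem \ref{th:main} shows that $m_\gamma$ is positive somewhere.\hfill$\Box$

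\section{Convex domains, Part I: the vector field}

By Theorem \ref{th:main} and Corollary \ref{coro}, Theorem \ref{th:convex} follows from the next proposition, after translating the pole to the origin.

\begin{prop}\label{prop:hardy}
Let $\Omega\neq\rt$ be a convex domain containing $0$. Then
$$\int_\Omega\frac{|\nabla\phi|^2}{|x|^2}\,dx\geq\frac14\int_\Omega\frac{\phi^2}{d^2|x|^2}\,dx\quad\hbox{for all }\phi\in\test .$$
\end{prop}

On $\Omega$, the function $d$ is the infimum of the distances to the boundaries of countably many half-spaces containing $\Omega$. By monotone convergence, we may thus assume that $\Omega$ is a finite intersection of half-spaces. So we have
$$d=\min_{0\leq i\leq N}d_i,\qquad d_i(x)=h_i+\nu_i\cdot x,$$
where the $\nu_i$ are distinct unit vectors and $c:=h_0=\min_ih_i>0$. Up to a null set, $\Omega$ is the disjoint union of the convex polyhedral cells $\mathcal C_i=\{x\in\Omega;\ d(x)=d_i(x)\}$. On $\Omega$ we set
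$$\rho=|x|^2,\qquad p=\rho+4cd,\qquad f=d_0-d\geq0,\qquad\sigma=d+d_0=2d+f .$$

\step{4.1} We define the field.

Fix a cell $\mathcal C_i$ with $i\neq0$, and write $\nu=\nu_i$. We introduce the constants
$$q=h_i-c\geq0,\qquad\kappa=1-\nu\cdot\nu_0\in(0,2].$$
In this cell,
\begin{equation}\label{eq:scalar}
x\cdot\nu=d-c-q,\qquad x\cdot\nu_0=d_0-c,\qquad x\cdot(\nu_0-\nu)=q+f .
\end{equation}
Moving from $x$ in the direction $\nu$, one reaches the plane $\{d_i=d_0\}$ at the point $\bar x=x+t\nu$, where $t=f/\kappa$. We let
$$\ell=d+t,\qquad\bar\rho=|\bar x|^2,\qquad\bar p=\bar\rho+4c\ell,\qquad\hat\rho=\rho+td,$$
and
\begin{equation}\label{def:xi}
b=\frac{2qd_0}{\hat\rho},\qquad\delta=(\kappa-b)_+,\qquad\eta=\frac{4c}{\bar p},\qquad\xi=\eta\,t\,\delta .
\end{equation}
If $q=0$ we take $b=0$. If $q>0$, the origin is not in the closure of $\mathcal C_i$. In both cases $\xi$ is nonnegative and Lipschitz on compact subsets of $\mathcal C_i$. In the cell $\mathcal C_0$ we put $\nu=\nu_0$ and $q=\kappa=\xi=0$.

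The field is defined cell by cell by
\begin{equation}\label{def:X}
X=\frac xp-\frac\rho{\sigma p}\,\nu_0-\beta\nu,\qquad\beta=\frac\rho{\sigma p}\left(\frac f{2d}+\xi\right)\geq0 .
\end{equation}
In $\mathcal C_0$ it equals $-\nabla\log\sqrt{d/p}$. Up to a constant, $\sqrt{d/p}$ is there the ratio of the half-space Green's function of \cite{BFL} to $\Gamma$. In the interior of each cell, we set
$$\mathcal N=\rho\,\dv\frac X\rho-|X|^2-\frac1{4d^2}.$$

\step{4.2} We claim that Proposition \ref{prop:hardy} holds if $\mathcal N\geq0$ almost everywhere.

The first two terms of $X/\rho$ are continuous across the interfaces between cells. The singularity $x/(\rho p)$ at the origin is too weak to create a Dirac mass. On the interface of $\mathcal C_i$ with $\mathcal C_j$, the outer normal of $\mathcal C_i$ is $n=(\nu_i-\nu_j)/|\nu_i-\nu_j|$, so that $\nu_i\cdot n\geq0$. Integrating by parts in each cell, we find
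$$0\leq\int_\Omega\frac{|\nabla\phi+\phi X|^2}\rho\,dx=\int_\Omega\left(|\nabla\phi|^2-\frac{\phi^2}{4d^2}-\mathcal N\phi^2\right)\frac{dx}\rho-\sum_i\int_{\partial\mathcal C_i}\frac\beta\rho\,(\nu_i\cdot n)\,\phi^2 .$$
Every boundary integral is nonnegative, and the claim follows.\hfill$\Box$

\step{4.3} We compute $\mathcal N$. A prime denotes the derivative in the direction $\nu$. We claim that $\mathcal E:=\sigma^2dp^2\mathcal N/\rho$ is given by
\begin{align}
\mathcal E={}&f\,\Sigma-4cd\sigma\left(\kappa-\frac{q\sigma}\rho\right)-d\sigma p\,\xi'\label{eq:E}\\
&+\xi\Big[\rho\big((\kappa-\xi)d-f\big)+4d\sigma(d-q)+4c(2-\kappa)d^2\Big],\nonumber
\end{align}
where
$$\Sigma=\kappa\rho+4d\sigma-2q\sigma .$$

Write $X=X_1+\frac\rho{2dp}F$, with
$$X_1=\frac{x+2c\nu}p-\frac\nu{2d}=\frac12\nabla\log\frac pd,\qquad F=\frac{2d}\sigma\,(\nu-\nu_0-\xi\nu).$$
By \eqref{eq:scalar}, we have $|x+2c\nu|^2=p-4cq$, $(x+2c\nu)\cdot\nu=d+c-q$ and $2x\cdot X_1/\rho=(d+c+q)/(dp)$. It follows that
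$$\rho\,\dv\frac{X_1}\rho-|X_1|^2-\frac1{4d^2}=\frac{12cq}{p^2}-\frac{2q}{dp}=-\frac{2q(\rho-2cd)}{dp^2}.$$
Adding a field $Z$ to $X_1$ adds $\frac{\rho p}d\dv(\frac d{\rho p}Z)-|Z|^2$ to this expression. Taking $Z=\frac\rho{2dp}F$, we get
\begin{equation}\label{eq:N}
\frac{2dp^2}\rho\,\mathcal N=p\,\dv F-4(x+2c\nu)\cdot F-\frac\rho{2d}|F|^2-4q+\frac{8cdq}\rho .
\end{equation}
Since $\nabla\sigma=\nu+\nu_0$ is orthogonal to $\nu-\nu_0$, we have
\begin{align*}
\dv F&=\frac{2\kappa}\sigma-\frac{2(f+\kappa d)}{\sigma^2}\,\xi-\frac{2d}\sigma\,\xi',\\
(x+2c\nu)\cdot F&=\frac{2d}\sigma\big(2c\kappa-q-f-\xi(d+c-q)\big),\\
|F|^2&=\frac{4d^2}{\sigma^2}\left(2\kappa-2\kappa\xi+\xi^2\right).
\end{align*}
Insert these in \eqref{eq:N} and multiply by $\sigma^2/2$. Using $p=\rho+4cd$ and $\sigma=2d+f$, we obtain \eqref{eq:E}.\hfill$\Box$

\section{Convex domains, Part II: the sign of $\mathcal E$}

In $\mathcal C_0$ we have $f=q=\kappa=\xi=0$, hence $\mathcal E=0$. It remains to prove that $\mathcal E\geq0$ almost everywhere in a cell $\mathcal C_i$ with $i\neq0$. We work in its interior, where $t>0$. All the geometry that we need is contained in the following lemma.

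\begin{lem}\label{lem:geom}
For all $z\in\rt$ and $\tau\in\rr$,
$$\kappa|z|^2\geq2\tau\big(z\cdot(\nu_0-\nu)-\tau\big)+\kappa\,(\tau-z\cdot\nu_0)^2 .$$
\end{lem}

\noindent{\it Proof:} Let $\bot$ denote the component orthogonal to $\nu_0$. Then $|\nu^\bot|^2=\kappa(2-\kappa)$ and $z\cdot(\nu_0-\nu)=\kappa\,z\cdot\nu_0-z^\bot\cdot\nu^\bot$. The difference of the two sides is therefore $\kappa^{-1}|\kappa z^\bot+\tau\nu^\bot|^2$.\hfill$\Box$

\medskip\noindent Taking $z=x$ and $\tau=\sigma$, and using \eqref{eq:scalar}, we get
\begin{equation}\label{ineq:Sigma}
\Sigma\geq\kappa(d+c)^2\geq4cd\kappa .
\end{equation}
We also record that
\begin{equation}\label{eq:top}
\bar x\cdot\nu_0=\ell-c,\qquad\bar x\cdot(\nu_0-\nu)=q,\qquad\bar p-p=t(2d+2c-2q+t).
\end{equation}
The first relation gives $\bar p\geq(\ell+c)^2\geq4ct$, so that $\xi\leq\delta$. Finally,
$$d_0\leq\sigma\leq2d_0,\qquad\kappa\ell=f+\kappa d\leq\sigma .$$

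\step{5.1} We claim that $\mathcal E\geq0$ almost everywhere on $\{b\geq\kappa\}$.

There $\xi=0$, and $\xi'=0$ almost everywhere. Since $\rho\leq\hat\rho$, we have
$$\kappa-\frac{q\sigma}\rho\leq\kappa-\frac{\sigma b}{2d_0}\leq\frac{\kappa f}{2d_0}.$$
By \eqref{eq:E} and \eqref{ineq:Sigma}, $\mathcal E\geq f(\Sigma-4cd\kappa)\geq0$.\hfill$\Box$

\medskip\noindent From now on we work on $\{b<\kappa\}$, where $\kappa=\delta+b$.

\step{5.2} We claim that
\begin{equation}\label{ineq:A}
\frac{\mathcal E}{\eta td}\geq\delta A_1+bA_2,
\end{equation}
where
\begin{align*}
A_1&=\kappa(\rho+\bar\rho)+2qd_0+\sigma(6d+3t-2c-4q)+4c(2-\kappa)d,\\
A_2&=\sigma(3\ell+2c)-(\kappa\ell+\delta d)\,t-\frac{2c\kappa\ell\sigma}{d_0}+\frac{\sigma d}{d_0}(4c-t)(1-\delta).
\end{align*}

The point $\bar x$ does not move when $x$ moves in the direction $\nu$, so $\ell'=\eta'=0$. We also have $t'=-1$, $d_0'=1-\kappa$ and $\hat\rho'=\ell-2c-2q$. Hence
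\begin{equation}\label{eq:der}
\xi'=-\eta\delta-\eta t\,b',\qquad\hat\rho\,b'=2q(1-\delta)+b(2c-\ell).
\end{equation}
From $b\rho=2qd_0-btd$ we deduce
\begin{equation}\label{eq:Sigma}
\Sigma=\delta\rho+d(4\sigma-2q-bt),\qquad\kappa-\frac{q\sigma}\rho=\delta+\frac{bf}{2d_0}-\frac{\sigma btd}{2d_0\rho}.
\end{equation}
Insert the second identity of \eqref{eq:Sigma} and the first of \eqref{eq:der} in \eqref{eq:E}. Using $4c=\eta\bar p$ and the last identity of \eqref{eq:top}, we find that $\mathcal E/(\eta td)=I_1+I_2+I_3$, with
\begin{align*}
I_1&=\kappa\bar p\left(\frac\Sigma{4cd}-\frac{\sigma b}{2d_0}\right)-\frac{\delta\rho f}d,\\
I_2&=\sigma p\,b'+\frac{d\sigma^2\bar p\,b}{2d_0\rho},\\
I_3&=\delta\Big[\rho(\kappa-\xi)+\sigma(2d-t-2c-2q)+4c(2-\kappa)d\Big].
\end{align*}

\smallskip\noindent{\it Estimate of $I_1$.} By \eqref{ineq:Sigma}, the parenthesis in $I_1$ is at least $\kappa-b=\delta$. We split $\bar p=\bar\rho+4c\ell$. We use this lower bound for the first part, and the first identity of \eqref{eq:Sigma} for the second. Since $\kappa\ell-f=\kappa d$, we get
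$$I_1\geq\kappa\delta(\rho+\bar\rho)+\kappa\ell\left(4\sigma-2q-bt-\frac{2c\sigma b}{d_0}\right).$$

\smallskip\noindent{\it Estimate of $I_2$.} We write $p=\hat\rho+d(4c-t)$ and use \eqref{eq:der}, together with $2q/\hat\rho=b/d_0$. Since $\sigma\geq d_0$ and $\rho\leq\hat\rho$, this gives
$$I_2\geq2\sigma q(1-\delta)+\sigma b(2c-\ell)+\frac{\sigma db}{d_0}(4c-t)(1-\delta)+\frac{\sigma db}{\hat\rho}\left[(4c-t)(2c-\ell)+\frac{\bar p}2\right].$$
The last bracket is nonnegative. This is clear if $\ell\leq2c$, because $t\leq\ell$. If $\ell>2c$, the bracket is at least
$$\tfrac12(\ell+c)^2-4c(\ell-2c)=\tfrac12(\ell-3c)^2+4c^2 .$$
So the last term can be dropped.

\smallskip\noindent{\it Estimate of $I_3$.} Since $\xi\leq\delta$, we have $\rho(\kappa-\xi)\geq\rho b=2qd_0-btd$.

\smallskip\noindent We add the three estimates, write $4\kappa\ell\sigma=4\ell\sigma(\delta+b)$, and drop the term $2q(\sigma-\kappa\ell)\geq0$. The result is \eqref{ineq:A}.\hfill$\Box$

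\step{5.3} We claim that $bA_2\geq-2cd\kappa\delta$.

We have $\kappa\ell\leq\sigma$, $\delta d\leq\sigma$ and $d(1-\delta)\leq d_0$. So the terms of $A_2$ that contain $t$ explicitly add up to at least $-3\sigma t$, which is absorbed by $3\sigma\ell$. Since $d_0-\kappa\ell=(1-\kappa)d$, we are left with
$$A_2\geq\frac{2c\sigma d}{d_0}\big(1-\kappa+2(1-\delta)\big)=\frac{2c\sigma d}{d_0}(3-3\kappa+2b).$$
If $\kappa\leq1$, this is nonnegative and we are done. If $1<\kappa\leq2$, then
$$b(3-3\kappa+2b)+(\kappa-1)\delta=2(b-\kappa+1)^2+(\kappa-1)(2-\kappa)\geq0 .$$
Hence $bA_2\geq-4cd(\kappa-1)\delta\geq-2cd\kappa\delta$.\hfill$\Box$

\step{5.4} We claim that $A_1\geq2cd\kappa$.

Using $d_0=d+f$ and $\sigma=2d+f$, and then $1-\kappa\geq-\kappa/2$, we get
\begin{align*}
A_1-2cd\kappa&=\kappa(\rho+\bar\rho)-2q(f+3d)+\sigma(6d+3t)-2cf+4cd(1-\kappa)-2cd\kappa\\
&\geq\kappa(\rho+\bar\rho)-2q(f+3d)+\sigma(6d+3t)-2cf-4cd\kappa .
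\end{align*}
Apply Lemma \ref{lem:geom} with $(z,\tau)=(x,f+\frac32d)$ and with $(z,\tau)=(\bar x,\frac32d)$. By \eqref{eq:scalar} and \eqref{eq:top}, the sum of the two inequalities is
$$\kappa(\rho+\bar\rho)\geq2q(f+3d)-3df-9d^2+\kappa\left[\left(c+\tfrac d2\right)^2+\left(c+\tfrac d2-t\right)^2\right].$$
The terms containing $q$ cancel. Substituting $f=\kappa t$, we arrive at
$$A_1-2cd\kappa\geq3d^2+6dt+\kappa\left[\left(c-\tfrac d2\right)^2+\left(c-\tfrac d2-2t\right)^2\right]>0 .$$
This proves the claim.\hfill$\Box$

\medskip\noindent By Steps 5.2 to 5.4, $\mathcal E\geq0$ on $\{b<\kappa\}$. Together with Step 5.1, this shows that $\mathcal N\geq0$ almost everywhere. By Step 4.2, Proposition \ref{prop:hardy} holds, and Theorem \ref{th:convex} is proved.\hfill$\Box$

\section{Proof of Proposition \ref{prop:BN}}

If $\lambda_1(\Omega)=0$, the statement is the Sobolev inequality. Otherwise, write $\lambda_1(\Omega)=4k^2$ with $k>0$. We check (E) for $V=k^2$.

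Let $y\in\Omega$ and $\phi\in\test$. Set $r=|x-y|$, $r_0=\frac{\pi}{2k}$ and $\theta=k\min(r,r_0)$. We use the standard localization formula
\begin{equation}\label{eq:ims}
|\nabla\phi|^2=|\nabla(\phi\sin\theta)|^2+|\nabla(\phi\cos\theta)|^2-k^2\phi^2\,{\bf 1}_{\{r<r_0\}} .
\end{equation}

The function $r^{-1}\phi\sin\theta$ is Lipschitz, with compact support in $\Omega$. Since $r^{-1}$ is harmonic away from $y$ and $\phi\sin\theta$ vanishes at $y$, we have
$$\int\frac{|\nabla(\phi\sin\theta)|^2}{r^2}\,dx=\int\left|\nabla\frac{\phi\sin\theta}r\right|^2dx\geq4k^2\int\frac{\phi^2\sin^2\theta}{r^2}\,dx .$$

Next, let $g=\phi\cos\theta$. On each ray issuing from $y$, we expand $\int_0^{r_0}(\partial_rg+2kg\tan\theta)^2dr\geq0$ and integrate by parts. The boundary term is $2k\phi^2\sin\theta\cos\theta$, which vanishes at both ends. Integrating over the directions, we obtain
$$\int\frac{|\nabla(\phi\cos\theta)|^2}{r^2}\,dx\geq2k^2\int_{\{r<r_0\}}\frac{\phi^2(\cos^2\theta-\sin^2\theta)}{r^2}\,dx .$$

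Insert both estimates in \eqref{eq:ims}. On $\{r<r_0\}$, the coefficient of $\phi^2/r^2$ is
$$4k^2\sin^2\theta+2k^2(\cos^2\theta-\sin^2\theta)-k^2=k^2,$$
and on $\{r\geq r_0\}$ it is $4k^2$. Hence \eqref{ineq:E} holds with $V=\lambda_1(\Omega)/4$, and Theorem \ref{th:main} gives the result.\hfill$\Box$

\end{document}
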